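\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\db}{\overline\partial}
\newcommand{\wi}{\widetilde}
\newcommand{\conv}{\rightsquigarrow}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Bergman kernels and the distribution of asymptotic syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}

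\begin{abstract}
We apply the localization of Bergman kernels to the Betti numbers of a
projective manifold embedded by a very positive line bundle. We prove a Morse
inequality which bounds them by those of a flat model, and we estimate the
model at the center of the Betti table. It follows that the conjecture of Ein,
Erman and Lazarsfeld on the normal distribution of Betti numbers holds for the
middle row of every manifold of odd dimension, with an explicit normalization,
and that the other rows are of smaller order. We also show that the conjecture
is false for the last row in every dimension $n\geqslant4$.
\end{abstract}

\maketitle
\setcounter{section}{-1}
\section{Introduction}\label{s0}

The Betti table of a projective manifold counts the equations of an embedding
and the successive relations among them. Let $X$ be a complex projective
manifold of dimension $n$, let $L$ be an ample line bundle, and put
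$V=H^0(X,L)$, $r=\dim V-1$. The entry $k_{p,q}(X;L)$ in column $p$ and row $q$
is the dimension of the cohomology $K_{p,q}(X;L)$ of the Koszul complex
\cite{G}
\[
\Lambda^{p+1}V\otimes H^0(X,L^{q-1})\to\Lambda^{p}V\otimes H^0(X,L^{q})\to
\Lambda^{p-1}V\otimes H^0(X,L^{q+1}).
\]
Take $L_d=A^d\otimes A_0$, with $A$ ample and $A_0$ arbitrary. Ein and
Lazarsfeld \cite{EL} proved that $k_{p,q}(X;L_d)\neq0$ for
$1\leqslant q\leqslant n$ and $Cd^{q-1}\leqslant p\leqslant r_d-Cd^{n-1}$, and
Park \cite{P} showed that the lower limit has the correct order. Thus each of
these rows is nonzero in almost all columns.

Much less is known about the size of the entries. From the case of curves and
from a random model of Betti tables, Ein, Erman and Lazarsfeld were led to the
following statement (see also the survey \cite{EL2}).

\begin{conj}[\cite{EEL}]
For each $1\leqslant q\leqslant n$ there are constants $F_q(d)$ such that
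\begin{equation}\label{0.1}
F_q(d)\,k_{p_d,q}(X;L_d)\to e^{-a^2/2}\qquad\text{whenever}\quad
\frac{2p_d-r_d}{\sqrt{r_d}}\to a\in\mathbb R .
\end{equation}
\end{conj}

They proved it for $n=1$. Analogues were obtained by Erman and Yang \cite{EY}
for random flag complexes. Bruce \cite{Br} studied Hirzebruch surfaces whose
polarization grows in a direction which is only semi-ample, and found both
normal and non-normal rows. Numerical evidence for $\bP^2$ is given in
\cite{BEGY}. As far as we know, \eqref{0.1} has been neither proved nor
disproved for any row of any manifold of dimension $n\geqslant2$.

In this paper we prove \eqref{0.1} for the middle row in all odd dimensions,
and we disprove the conjecture in all dimensions $n\geqslant4$. The first
result depends only on the local geometry of the polarization, so we may let
the manifold vary as well.

\begin{defn}\label{d0.1}
A sequence $(X_d,L_d)$ of connected compact complex manifolds of dimension $n$
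with Hermitian holomorphic line bundles is \emph{asymptotically flat} if there
are $R_d\to\infty$ and $\varepsilon_d\to0$ with the following property. For
every $x\in X_d$ there exist a holomorphic embedding $F$ of the ball
$B(0,R_d)\subset\bC^n$ into $X_d$, with $F(0)=x$, and a holomorphic frame $e$
of $F^*L_d$, such that
\begin{equation}\label{0.2}
|e|^2=e^{-\varphi},\qquad
\big\|\varphi-\pi|z|^2\big\|_{\mathcal C^4(B(0,R_d))}\leqslant\varepsilon_d .
\end{equation}
\end{defn}

The sequence $(X,A^d\otimes A_0)$ is asymptotically flat. Indeed, in suitable
coordinates and frames centered at $x$ its weight is
$d(\pi|w|^2+O(|w|^3))$, uniformly in $x$, and we take $z=\sqrt d\,w$ and
$R_d=d^{1/12}$. The same holds whenever $c_1(L_d)/t_d$ tends to a K\"ahler
class for some $t_d\to\infty$. Polarized abelian varieties whose shortest
period has length tending to infinity give further examples.

Define the tangent numbers by $\tan x=\sum_nT_nx^n/n!$. Thus $T_1=1$, $T_3=2$,
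$T_5=16$. Our main result is:

\begin{thm}\label{t0.2}
Let $(X_d,L_d)$ be asymptotically flat, $r_d=\dim H^0(X_d,L_d)-1$, and suppose
that $p_d/r_d\to1/2$. Then for every $q\geqslant0$,
\begin{equation}\label{0.3}
\lim_{d\to\infty}\frac{k_{p_d,q}(X_d;L_d)}{r_d\binom{r_d}{p_d}}=
\begin{cases}2^{-n}\,T_n&\text{if $n$ is odd and $q=(n+1)/2$},\\
0&\text{otherwise}.\end{cases}
\end{equation}
\end{thm}

By Stirling's formula,
$\binom{r}{p}\sim2^r\sqrt{2/(\pi r)}\,e^{-a^2/2}$ when $(2p-r)/\sqrt r\to a$.
Hence:

\begin{cor}\label{t0.3}
For every projective manifold $X$ of odd dimension $n$, the law \eqref{0.1}
holds in the row $q=(n+1)/2$, with
\begin{equation}\label{0.4}
F_q(d)=\frac{2^{\,n-r_d}}{T_n}\sqrt{\frac{\pi}{2r_d}}\,.
\end{equation}
The total Betti numbers $\sum_qk_{p_d,q}(X;L_d)$ obey the same law.
\end{cor}

We can test \eqref{0.3} on the rational normal curve of degree $r$. There
$k_{p,1}=p\binom r{p+1}$, which is asymptotic to $\frac r2\binom rp$ when
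$p/r\to1/2$, in agreement with $T_1=1$.

Theorem \ref{t0.2} shows that the other rows are negligible at the center of
the table, although they do not vanish. A row can be so small there that it
violates \eqref{0.1}.

\begin{thm}\label{t0.4}
Let $n\geqslant4$, $X=\bP^2\times\bP^{n-2}$ and $L_d=\cO(d,d)$. There is $c>0$
with the following property. Let $a>0$, $p_d=\lfloor r_d/2\rfloor$ and
$p'_d=\lfloor(r_d-a\sqrt{r_d})/2\rfloor$. Then for large $d$,
\begin{equation}\label{0.5}
k_{p'_d,n}(X;L_d)\leqslant
\exp\Big(-\frac{a^2}2-c\,a\,d^{(n-4)/2}\Big)\,k_{p_d,n}(X;L_d).
\end{equation}
Hence \eqref{0.1} fails for $q=n$, whatever the choice of $F_n(d)$.
\end{thm}

We do not decide \eqref{0.1} for surfaces, or for the rows and manifolds not
covered by these two statements.

Our approach comes from the work of Ma and Marinescu \cite{MM} on generalized
Bergman kernels, which builds on the analytic localization of Bismut and
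Lebeau \cite{BL}. In \cite{MM} a spectral gap makes the Bergman projection
local, a rescaling turns it into the Bargmann--Fock projection, and a manifold
and its coverings therefore have the same asymptotics. We apply this principle
to the Koszul differential $\psi$ of a linear system of fixed dimension, for
which $\psi^*\psi$ is a Toeplitz operator with a matrix symbol. By
transplanting theta functions to $X_d$ we bound the syzygies of $X_d$ by
those of one fixed abelian variety (Theorem \ref{t1.3}). This bound is an
analogue of Demailly's holomorphic Morse inequalities \cite{De2}, and the use
of moments in its proof follows L\"uck \cite{Lu}.

The model is then estimated algebraically, by adding one variable at a time.
We show that at each step the Koszul homology satisfies the hard Lefschetz
theorem up to a small defect, and this confines it to the middle row. The basic
input is the invertibility of a Toeplitz matrix of contractions, which occurs
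in the work of Landsberg and Ottaviani \cite{LO} on border rank. The proof of
Theorem \ref{t0.4} is independent of this analysis. It combines a large
deviation estimate with the threshold inequality of Bollob\'as and Thomason
\cite{BT}.

Section \ref{s1} contains the Morse inequality and Section \ref{s2} the
estimate for the model. Theorems \ref{t0.2} and \ref{t0.4} are deduced in
Section \ref{s3}.

\section{Localization of Koszul homology}\label{s1}

Our aim here is to compare the syzygies of an asymptotically flat sequence
with those of an abelian variety. In Section \ref{s1.1} we reduce to linear
systems of fixed dimension. In Section \ref{s1.2} we use the spectral gap to
find the limit of the Bergman projection. The comparison is carried out in
Section \ref{s1.3}.

\subsection{Koszul homology}\label{s1.1}
Let $N$ be a graded vector space on which a vector space $U$, with basis
$(e_s)$, acts by commuting operators of degree $D$. Let $\iota_s$ be the
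contraction of $\Lambda U$ with the $s$-th element of the dual basis. The
differential $\psi=\sum_s\iota_s\otimes e_s$ maps $\Lambda U\otimes N_y$ to
$\Lambda U\otimes N_{y+D}$. We write $\cH(U;N)_y$ for the homology at
$\Lambda U\otimes N_y$, \emph{summed over all exterior degrees}. When $N$ is
the section ring of $L$ and $U\subset H^0(X,L)$, we write $\cH(U;L)_q$.

We use the following standard facts. The elements of $U$ act by zero on
$\cH(U;N)$. If $U'\subset U$ is spanned by an $N$-regular sequence, then
$\cH(U;N)\simeq\cH(U/U';N/U'N)$, compatibly with both degrees. If
$U=U'\oplus U''$, the filtration by the exterior degree in $U''$ gives a
spectral sequence with first page $\Lambda U''\otimes\cH(U';N)$. From its
second page,
\begin{equation}\label{1.1}
\dim\cH(U;N)_y\leqslant\dim\cH\big(U'';\cH(U';N)\big)_y .
\end{equation}
From its first page, for $U\subset H^0(X,L)$ of dimension $u$,
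\begin{equation}\label{1.2}
k_{p,q}(X;L)\leqslant\dim\cH(U;L)_q\cdot
\max_{0\leqslant b\leqslant u}\binom{r+1-u}{p-b}.
\end{equation}

\subsection{Spectral gap and rescaling}\label{s1.2}
Let $(X_d,L_d)$ be asymptotically flat. We give $X_d$ the K\"ahler form
$\omega_d=c_1(L_d,h^{L_d})$, with volume form $dv$ and volume $v_d$. In the
charts \eqref{0.2} the ratio of $\omega_d$ to the Euclidean metric tends
uniformly to $1$. In particular $v_d\to\infty$.

Fix $j\geqslant1$, and let $P_d$ be the orthogonal projection of
$L^2(X_d,L_d^j)$ onto $H^0(X_d,L_d^j)$. The Ricci curvature of $\omega_d$ is
$O(\varepsilon_d)$. Hence, for $d$ large independently of $j$, the
Bochner--Kodaira formula gives the vanishing theorem and the spectral gap
\cite{De1}:
\begin{equation}\label{1.3}
H^i(X_d,L_d^j)=0\quad(i>0),\qquad
\|s-P_ds\|_{L^2}\leqslant C\,\|\db s\|_{L^2}.
\end{equation}

The model for $P_d$ is the orthogonal projection $P$ of
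$L^2_j=L^2(\bC^n,e^{-j\pi|z|^2})$ onto the Fock space of entire functions. Its
reproducing vector at $0$ is the constant $j^n$, of squared norm $j^n$.
Consider any sequence of charts $(F_d,e_d)$ as in \eqref{0.2}, with radii
tending to infinity and errors tending to zero. For $f\in L^2_j$ let $E_df$ be
the section equal to $fe_d^j$ on the chart and to $0$ elsewhere. The operators
$E_d$ are uniformly bounded, and $\langle E_df,E_dg\rangle\to\langle
f,g\rangle$. We write
\[
s_d\conv f\qquad\text{if}\quad\|s_d-E_df\|_{L^2}\to0 .
\]
For $x\in X_d$, let $\kappa_x\in H^0(X_d,L_d^j)$ represent the evaluation at
$x$ with respect to a unit vector of the fiber. At $x_d=F_d(0)$ we choose this
vector to be a positive multiple of $e_d^j$.

\begin{lemma}\label{t1.1}
If $s_d\conv f$, then $P_ds_d\conv Pf$. Moreover $\kappa_{x_d}\conv j^n$.
\end{lemma}

\begin{proof}
We may assume that $s_d=E_df$, and by density that $f$ is either a holomorphic
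polynomial or orthogonal to the Fock space.

In the first case, cut off $E_df$ at half the radius of the chart. This
changes it by $o(1)$ and produces a section whose $\db$ tends to $0$ in $L^2$.
By \eqref{1.3}, $P_dE_df\conv f$.

In the second case, write $P_dE_df=g_de_d^j$ on the chart and extend $g_d$ by
zero. The $g_d$ are bounded in $L^2_j$, and their weak limit points are
entire. Therefore
\[
\|P_dE_df\|^2=\langle E_df,P_dE_df\rangle=\langle f,g_d\rangle+o(1)\to0 .
\]

Finally, by the mean value property on the unit ball, evaluation at $x_d$ is
the scalar product with a section $\eta_d$, where $\eta_d\conv\eta$ and $\eta$
represents evaluation at $0$ on the Fock space. Hence
$\kappa_{x_d}=P_d\eta_d\conv P\eta=j^n$.
\end{proof}

The points $x_d$ were arbitrary, so we obtain:

\begin{cor}\label{t1.2}
The Bergman function $\|\kappa_x\|^2$ tends to $j^n$ uniformly on $X_d$. In
particular $L_d$ is globally generated for large $d$, and
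\begin{equation}\label{1.4}
\dim H^0(X_d,L_d^j)=(j^n+o(1))\,v_d .
\end{equation}
\end{cor}

\subsection{A Morse inequality}\label{s1.3}
Let $Y=\bC^n/\Gamma$ be an abelian variety with an ample line bundle $\cL$, and
put $v_Y=c_1(\cL)^n/n!$. We choose the metric of $\cL$ and the linear
coordinates so that the pull-back of $\cL$ to $\bC^n$ is trivial with weight
$\pi|z|^2$. Sections of $\cL$ are then entire functions $\theta$, and
$\theta\,\overline{\theta'}\,e^{-\pi|z|^2}$ is $\Gamma$-periodic for any two of
them.

\begin{thm}\label{t1.3}
Let $U\subset H^0(Y,\cL)$ have dimension $u$. For large $d$ there are
subspaces $U_d\subset H^0(X_d,L_d)$ of dimension $u$ such that, for
$1\leqslant q\leqslant n+1$,
\begin{equation}\label{1.5}
\limsup_{d\to\infty}\frac{\dim\cH(U_d;L_d)_q}{v_d}\leqslant
\frac{\dim\cH(U;\cL)_q+2^u}{v_Y}\,.
\end{equation}
\end{thm}

\begin{proof}
Let $\theta_1,\dots,\theta_u$ be a basis of $U$, and give $\Lambda U$ the
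metric in which the exterior monomials are orthonormal. Put
\[
\Psi(z)=\sum_s\theta_s(z)\iota_s,\qquad G(z)=e^{-\pi|z|^2}\Psi(z)^*\Psi(z).
\]
Then $G$ is a smooth periodic function with values in
$\operatorname{End}(\Lambda U)$.

\emph{Step 1: transplanting $U$.}
Let $\rho_d=R_d/10$, and choose a maximal $\rho_d$-separated set
$\{x_\alpha\}$ in $X_d$. It has $O(v_d\rho_d^{-2n})$ elements. Let
$(F_\alpha,e_\alpha)$ be the chart at $x_\alpha$. The sets
$W_\alpha=F_\alpha(B(0,2\rho_d))$ cover $X_d$, so the cells
$C_\alpha=W_\alpha\setminus\bigcup_{\beta<\alpha}W_\beta$ form a partition. Let
$\Sigma_d$ be the $\sqrt{\rho_d}$-neighborhood of
$\bigcup_\alpha\partial W_\alpha$. Its volume is
$O(v_d\rho_d^{-1/2})=o(v_d)$.

Let $\chi:X_d\to[0,1]$ be a $1$-Lipschitz function, equal to $0$ within
distance $1$ of $\bigcup_\alpha\partial W_\alpha$ and to $1$ at distance at
least $2$. Define a section of $L_d$ by
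$\wi\theta_s=\chi\,\theta_s(z)\,e_\alpha$ on $C_\alpha$. It is Lipschitz and
uniformly bounded, and $\db\wi\theta_s$ is uniformly bounded and supported in
$\Sigma_d$. Let $\sigma_s$ be its projection on $H^0(X_d,L_d)$. By
\eqref{1.3},
\begin{equation}\label{1.6}
\|\sigma_s-\wi\theta_s\|_{L^2}^2=o(v_d).
\end{equation}

Fix $j\geqslant1$. On $\Lambda U\otimes H^0(X_d,L_d^j)$ consider the Koszul
differential $\psi_d=\sum\iota_s\otimes\sigma_s$ and the operator
$\wi\psi_d=\sum\iota_s\otimes\wi\theta_s$, both with values in
$\Lambda U\otimes L^2(X_d,L_d^{j+1})$. By \eqref{1.6} and Corollary \ref{t1.2},
their difference satisfies the Hilbert--Schmidt estimate
\begin{equation}\label{1.7}
\|\psi_d-\wi\psi_d\|_{HS}^2\leqslant
C\sum_s\int_{X_d}|\sigma_s-\wi\theta_s|^2\,\|\kappa_x\|^2\,dv=o(v_d).
\end{equation}
Moreover $\mathcal T_d=\wi\psi_d^*\wi\psi_d$ is the Toeplitz operator
$P_dG_dP_d$ with the uniformly bounded symbol
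$G_d=(\sum\wi\theta_s\iota_s)^*(\sum\wi\theta_s\iota_s)$.

\emph{Step 2: the limit of the spectrum.}
Let $\mu_d$ be the counting measure of the eigenvalues of $\mathcal T_d$,
divided by $v_d$. For $l\geqslant0$, with $w$ running over an orthonormal basis
of $\Lambda U$,
\begin{equation}\label{1.8}
\tr\mathcal T_d^l=\int_{X_d}\sum_w\big\langle(P_dG_d)^l(w\otimes\kappa_x),
w\otimes\kappa_x\big\rangle\,dv(x).
\end{equation}
The integrand is uniformly bounded. Its model is the continuous periodic
function
\[
m_l(\zeta)=\sum_w\big\langle\big(P\,G(\cdot+\zeta)\big)^l(w\otimes j^n),
w\otimes j^n\big\rangle_{L^2_j}.
\]

Take any points $x_d=F_\alpha(\zeta_d)\in C_\alpha\setminus\Sigma_d$, where
$\alpha$ depends on $d$. We recenter the chart by $z\mapsto z+\zeta_d$ and
multiply the frame by
$\exp(\pi z\cdot\overline\zeta_d+\pi|\zeta_d|^2/2)$. On the ball of radius
$\sqrt{\rho_d}/2$ the new chart satisfies \eqref{0.2}, and
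$G_d=(1+o(1))\,G(\cdot+\zeta_d)$. Along a subsequence we have
$\zeta_d\to\zeta$ modulo $\Gamma$, and then $s_d\conv f$ implies
$G_ds_d\conv G(\cdot+\zeta)f$. By Lemma \ref{t1.1}, the integrand of
\eqref{1.8} at $x_d$ tends to $m_l(\zeta)$. Thus the integrand is
$m_l\circ F_\alpha^{-1}+o(1)$, uniformly on the sets
$C_\alpha\setminus\Sigma_d$.

Now tile each chart by fundamental domains of $\Gamma$. The tiles which meet
$C_\alpha\setminus\Sigma_d$ lie in $C_\alpha$, and $\Sigma_d$ has volume
$o(v_d)$. Hence $v_d^{-1}\tr\mathcal T_d^l$ tends to the mean value of $m_l$
on $Y$. The $\mu_d$ are supported in a fixed interval, so they converge weakly
to a measure $\mu$ which has these mean values as its moments.

For $\delta>0$ we have
$1\leqslant1_{[0,\delta]}(\mathcal T_d)+\mathcal T_d/\delta$. We compress this
inequality to $\Ker\psi_d$ and take the trace. By \eqref{1.7},
\[
\dim\Ker\psi_d\leqslant v_d\,\mu_d([0,\delta])+o(v_d)/\delta .
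\]
Letting $d\to\infty$ and then $\delta\to0$, we get
\begin{equation}\label{1.9}
\limsup_{d\to\infty}v_d^{-1}\dim\Ker\psi_d\leqslant\mu(\{0\}).
\end{equation}

\emph{Step 3: the mass at zero.}
The coverings $Y_d=\bC^n/d\Gamma$ of $Y$, with the pull-backs of $\cL$, form an
asymptotically flat sequence. The moment computation of Step 2 applies to
their Toeplitz operators with symbol $G$, without any cells or cut-off. So
their normalized spectral measures also tend to $\mu$.

For a flat unitary line bundle $\xi\in\Pic^0(Y)$, let $\psi_\xi$ be the Koszul
differential on $\Lambda U\otimes H^0(Y,\cL^j\otimes\xi)$. Let $\mu_\xi$ be the
counting measure of the eigenvalues of $\psi_\xi^*\psi_\xi$, divided by $v_Y$.
The spaces $H^0(Y,\cL^j\otimes\xi)$ form a holomorphic vector bundle over
$\Pic^0(Y)$, and $\mu_\xi$ is continuous in $\xi$. Decomposing sections under
the covering group, we see that the normalized spectral measure on $Y_d$ is the
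average of $\mu_\xi$ over the $d$-torsion points. Therefore
$\mu=\int\mu_\xi\,d\xi$, where $d\xi$ is the Haar probability measure.

Since $\psi_\xi$ is holomorphic in $\xi$, its rank takes its maximal value
almost everywhere. Let $z_j$ be the dimension of the kernel of $\psi_\xi$ for
the trivial bundle $\xi$. We conclude that
\begin{equation}\label{1.10}
\mu(\{0\})\leqslant z_j/v_Y .
\end{equation}

\emph{Step 4: conclusion.}
By \eqref{1.4} we may perturb the $\sigma_s$ so that they become linearly
independent, without increasing the dimension of $\Ker\psi_d$ for
$1\leqslant j\leqslant n+1$. Let $U_d$ be their span, and let $z_{j,d}$ be
these dimensions. For $q\geqslant2$,
\[
\dim\cH(U_d;L_d)_q=z_{q,d}+z_{q-1,d}-2^u\dim H^0(X_d,L_d^{q-1}).
\]
The same formula holds on $Y$, where $\dim H^0(Y,\cL^j)=j^nv_Y$. So
\eqref{1.5} follows from \eqref{1.4}, \eqref{1.9} and \eqref{1.10}. For $q=1$
we use $\dim\cH(U_d;L_d)_1\leqslant z_{1,d}$ and
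$z_1\leqslant\dim\cH(U;\cL)_1+2^u$.
\end{proof}

\section{Estimating the model}\label{s2}

To use Theorem \ref{t1.3} we need a linear system with little homology outside
the middle row. We construct one for a polynomial ring in Section \ref{s2.3}
and carry it over to an abelian variety in Section \ref{s2.4}. Sections
\ref{s2.1} and \ref{s2.2} prepare the induction on the number of variables.

\subsection{A Toeplitz matrix of contractions}\label{s2.1}

\begin{lemma}\label{t2.1}
Let $\iota_0,\dots,\iota_{2m-2}$ be the contractions associated with distinct
elements of a basis of a vector space $W$. The operator
$\mathcal G=(\iota_{m-1+i-j})_{0\leqslant i,j<m}$ on $\Lambda W\otimes\bC^m$
satisfies
\[
\dim\Ker\mathcal G=\dim\Coker\mathcal G\leqslant2^{\dim W}\sqrt m .
\]
\end{lemma}

\begin{proof}
We may assume that $\dim W=2m-1$. Let
$\mathcal G_b:\Lambda^bW\otimes\bC^m\to\Lambda^{b-1}W\otimes\bC^m$ be the
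components of $\mathcal G$. We first show that $\mathcal G_m$ is bijective
(cf.\ \cite{LO}).

Let $V=\bC[s,t]_{2m}$ act on $N=\bigoplus_{y\geqslant0}\bC[s,t]_{m-1+2my}$,
graded by $y$. Put $s=1$. A cycle in $\Lambda^mV\otimes N_0$ is then a
polynomial $f(t_1,\dots,t_m;t)$, alternating in the $t_i$ and of degree less
than $m$ in $t$, which vanishes for $t=t_1$. It vanishes for $t=t_i$ for all
$i$, so it is zero. Now divide by the regular sequence $s^{2m},t^{2m}$. The
quotients of $V$, $N_0$ and $N_1$ have the bases $t^i$ with
$1\leqslant i<2m$, $0\leqslant i<m$ and $m\leqslant i<2m$ respectively. In
these bases the differential is $\mathcal G$. Thus $\mathcal G_m$ is injective,
and it is bijective for reasons of dimension.

Since $\mathcal G$ anticommutes with all contractions, its kernel and its image
are stable under them. Hence $\mathcal G_b$ is injective for $b\geqslant m$ and
surjective for $b\leqslant m$. Therefore
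\[
\dim\Ker\mathcal G
=m\sum_{b<m}\Big[\binom{2m-1}b-\binom{2m-1}{b-1}\Big]
=\frac m2\binom{2m}m\leqslant2^{2m-1}\sqrt m .\qedhere
\]
\end{proof}

\subsection{Adding one variable}\label{s2.2}
A finite-dimensional graded $\bC[t]$-module is a direct sum of \emph{strings},
that is, of shifts of the modules $\bC[t]/(t^\ell)$. A string occupies an
interval $I$ of $\ell$ consecutive degrees. We call $\ell$ its length, and the
midpoint $\gamma$ of $I$ its center. For $c\in\frac12\bZ$ we define its
\emph{defect} by
\begin{equation}\label{2.1}
\delta_c(I)=\#\big(I\setminus(2c-I)\big)=\min\big(\ell,\,2|\gamma-c|\big).
\end{equation}
The defect $\delta_c(H)$ of a module $H$ is the sum of the defects of its
strings. For $y<y^*$, the number of strings which contain exactly one of
$y,y^*$ is $\dim\Ker+\dim\Coker$ of the multiplication map $H_y\to H_{y^*}$.
Hence
\begin{equation}\label{2.2}
\delta_c(H)=\sum_{y<c}(\dim\Ker+\dim\Coker)\big(t^{2c-2y}:H_y\to
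H_{2c-y}\big).
\end{equation}
So $\delta_c(H)$ measures the failure of the hard Lefschetz theorem.

\begin{prop}\label{t2.2}
Let $1\leqslant\ell\leqslant D$, and let $U$ be spanned by the $D$ monomials
$e_j=t^jx^{D-j}$, $0\leqslant j<D$. Regard
$H=\cH\big(U;\bC[t,x]/(t^\ell)\big)$ as a graded $\bC[x]$-module. Then{\rm:}

{\rm(i)} $H$ is a sum of $2^{D-1}\ell$ strings, each of length at most $D$.

{\rm(ii)} $|\dim H_{y+1}-\dim H_y|\leqslant2^D$ for all $y$.

{\rm(iii)} $\delta_c(H)\leqslant2^{D+1}\ell^{3/2}$ for
$c=\frac{\ell-1}2+\frac{D-1}2$.
\end{prop}

\begin{proof}
Put $x=1$ and $Q=\Lambda U\otimes\bC[t]/(t^\ell)$. The part of degree $y$ of
the Koszul complex becomes the subspace $Q_y\subset Q$ of polynomials of degree
at most $y$ in $t$. Thus $Q_y=0$ for $y<0$ and $Q_y=Q$ for
$y\geqslant\ell-1$, and multiplication by $x$ is the inclusion. The
differential is $\psi=\sum_j\iota_jt^j$. It is exact on $Q$, with homotopy
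$e_0\wedge$. Hence $Z=\Ker\psi=\psi(Q)$ has dimension $2^{D-1}\ell$, and
\begin{equation}\label{2.3}
H_y=Z_y/\psi(Q_{y-D}),\qquad Z_y=Z\cap Q_y .
\end{equation}

The map $x:H_y\to H_{y+1}$ is injective for $y+1\leqslant D-1$ and surjective
for $y\geqslant\ell-1$. So every string contains the degree $D-1$, and
$H_{D-1}=Z$. Since $x^D\in U$ acts by zero, (i) follows. When $y$ increases by
one, the dimensions of $Z_y$ and of $\psi(Q_{y-D})$ each increase by at most
$2^D$. This gives (ii).

To prove (iii) we use \eqref{2.2}. If $y<0$, both $H_y$ and $H_{2c-y}$ vanish.
If $\ell-1\leqslant y<c$, both are equal to $Z$. There remain the values
$0\leqslant y\leqslant\ell-2$. For these, $2c-y=D+e$ with $e=\ell-2-y$, and we
must study
\begin{equation}\label{2.4}
Z_y\longrightarrow Z/\psi(Q_e).
\end{equation}
It suffices to bound the dimensions of its kernel and of its cokernel by
$2^D\sqrt\ell$. Put $h=\lfloor(\ell-1)/2\rfloor$.

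Suppose that $e\leqslant h$. The map $\mathcal G:Q_e\to Q/Q_y$ induced by
$\psi$ has the matrix $(\iota_{i-j})$, where $y<i<\ell$ and
$0\leqslant j\leqslant e$. This matrix is square of size $e+1$, and
$i-j\geqslant\ell-1-2e\geqslant0$. So Lemma \ref{t2.1} applies to it. The
kernel of \eqref{2.4} is $\psi(\Ker\mathcal G)$. Its cokernel
$Z/(Z_y+\psi(Q_e))$ injects into $\Coker\mathcal G$. Both bounds follow.

Suppose that $e>h$, so that $y\leqslant h$. The space $Z_h$ is contained in the
kernel of the square matrix $(\iota_{i-j})$, where $h\leqslant i\leqslant2h$
and $0\leqslant j\leqslant h$. By Lemma \ref{t2.1},
$\dim Z_y\leqslant\dim Z_h\leqslant2^D\sqrt\ell$. Since $h+1\geqslant\ell/2$,
we also have
\[
\dim Z/\psi(Q_e)\leqslant\dim Z/\psi(Q_h)
=2^{D-1}\ell-2^D(h+1)+\dim Z_h\leqslant2^D\sqrt\ell .
\]
Thus the source and the target of \eqref{2.4} both satisfy the required bound.
\end{proof}

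\subsection{The polynomial ring}\label{s2.3}
Let $S=\bC[x_1,\dots,x_{n+1}]$ and $D\geqslant1$. We define subspaces of $S_D$
by
\[
U_1=\bC x_1^D,\qquad
U_i=\operatorname{span}\{x_{i-1}^jx_i^{D-j}:0\leqslant j<D\}
\quad(2\leqslant i\leqslant n+1).
\]
Put $U=U_1\oplus\dots\oplus U_{n+1}$ and $u=\dim U=nD+1$.

\begin{thm}\label{t2.3}
For every $b\geqslant0$ there is $C>0$, depending only on $n$ and $b$, such that
\begin{equation}\label{2.5}
\dim\cH(U;S)_y\leqslant C\,2^uD^{n-1/4}\qquad\text{if}\quad
\Big|y-\frac{(n+1)D}2\Big|\geqslant\frac D2-b .
\end{equation}
\end{thm}

\begin{proof}
Define graded $\bC[x_i]$-modules $H^i$ by
\[
H^1=\bC[x_1]/(x_1^D),\qquad
H^i=\cH\big(U_i;H^{i-1}\otimes\bC[x_i]\big).
\]
We have $\cH(U_1;S)=H^1\otimes\bC[x_2,\dots,x_{n+1}]$. The spaces
$U_{i+1},U_{i+2},\dots$ do not involve $x_1,\dots,x_{i-1}$. Applying
\eqref{1.1} to $U_1$, then to $U_2$, and so on, we get
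\begin{equation}\label{2.6}
\dim\cH(U;S)_y\leqslant\dim H^{n+1}_y .
\end{equation}
The module $H^i$ is the direct sum, over the strings of $H^{i-1}$, of shifts of
the modules of Proposition \ref{t2.2}. In particular all strings have length at
most $D$.

Put $u_i=(i-1)D+1$ and $c_i=i(D-1)/2$. Let $2^{u_i}\nu_i$ be the number of
strings of $H^i$, and let $2^{u_i}\Delta_i=\delta_{c_i}(H^i)$. We claim that
\begin{equation}\label{2.7}
\nu_i\leqslant D^{i-1},\qquad\Delta_i\leqslant4D^{i-1/2}.
\end{equation}
We have $\nu_1=1/2$ and $\Delta_1=0$. The first inequality follows by induction
from Proposition \ref{t2.2}\,(i).

For the second, take a string $I$ of $H^{i-1}$, of length $\ell$ and center
$c_{i-1}+\eta$. It produces $2^{D-1}\ell$ strings of $H^i$. By Proposition
\ref{t2.2}\,(iii), their total defect with respect to $c_i+\eta$ is at most
$2^{D+1}D^{3/2}$. By \eqref{2.1}, replacing $c_i+\eta$ by $c_i$ increases each
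defect by at most $\min(D,2|\eta|)$. Since $\ell\leqslant D$,
\[
\ell\min(D,2|\eta|)\leqslant D\min(\ell,2|\eta|)=D\,\delta_{c_{i-1}}(I).
\]
Summing over $I$, we find
$\Delta_i\leqslant2D^{3/2}\nu_{i-1}+\frac D2\Delta_{i-1}$. This proves
\eqref{2.7}.

Now put $f(y)=2^{-u}\dim H^{n+1}_y$ and $c=c_{n+1}$. If
$|y-c|\geqslant D/2$, no string contains both $y$ and $2c-y$. Hence
\begin{equation}\label{2.8}
\sum_{|y-c|\geqslant D/2}f(y)\leqslant\Delta_{n+1}\leqslant4D^{n+1/2}.
\end{equation}
By Proposition \ref{t2.2}\,(ii),
$|f(y+1)-f(y)|\leqslant\nu_n\leqslant D^{n-1}$.

Let $y$ be as in \eqref{2.5}. Within distance $O(D^{3/4})$ of $y$ there are at
least $D^{3/4}$ integers $y'$ with $|y'-c|\geqslant D/2$. By \eqref{2.8}, one of
them satisfies $f(y')\leqslant4D^{n-1/4}$. Therefore $f(y)=O(D^{n-1/4})$, and
\eqref{2.5} follows from \eqref{2.6}.
\end{proof}

\subsection{The abelian model}\label{s2.4}

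\begin{cor}\label{t2.4}
Let $\Theta$ be a very ample line bundle on an abelian variety $Y$ of dimension
$n$. There is $C>0$ with the following property. For every $D\geqslant1$ and
$\cL=\Theta^D$ there is a subspace $U\subset H^0(Y,\cL)$, of dimension
$u=nD+1$, such that
\begin{equation}\label{2.9}
\frac{\dim\cH(U;\cL)_q+2^u}{v_Y}\leqslant C\,2^uD^{-1/4}
\qquad\text{for}\quad1\leqslant q\leqslant n+1,\quad q\neq\frac{n+1}2 .
\end{equation}
\end{cor}

\begin{proof}
Choose sections $x_1,\dots,x_{n+1}$ of $\Theta$ without common zero. The
section ring $R$ of $\Theta$ is a finite graded module over
$S=\bC[x_1,\dots,x_{n+1}]\subset R$. It contains a free submodule
$\bigoplus_iS(-a_i)$ whose quotient $R'$ is a torsion module, so that
$\dim R'_y=O(y^{n-1})$. Take $U$ as in Section \ref{s2.3}. By the long exact
sequence of homology,
\[
\dim\cH(U;\cL)_q=\dim\cH(U;R)_{qD}\leqslant
\sum_i\dim\cH(U;S)_{qD-a_i}+2^u\dim R'_{qD}.
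\]
Since $|q-\frac{n+1}2|\geqslant\frac12$, Theorem \ref{t2.3} applies with
$b=\max a_i$. So the right side is $O(2^uD^{n-1/4})$. Finally
$v_Y=D^nc_1(\Theta)^n/n!$.
\end{proof}

\section{Applications}\label{s3}

We now return to the conjecture. Section \ref{s3.1} determines the center of
the Betti table, and Section \ref{s3.2} gives the counterexample.

\subsection{Proof of Theorem \ref{t0.2}}\label{s3.1}
We omit the index $d$, and we put $V=H^0(X,L)$. By \eqref{1.4}, $r\sim v_d$.

\emph{The extreme rows.} Clearly $k_{p,0}=0$ for $p>0$. Let $M$ be the kernel
of the surjection $V\otimes\cO\to L$. The exact sequences
\[
0\to\Lambda^bM\to\Lambda^bV\otimes\cO\to\Lambda^{b-1}M\otimes L\to0
\]
and the vanishing in \eqref{1.3} give, for $q\geqslant2$,
\[
K_{p,q}\simeq H^1(X,\Lambda^{p+1}M\otimes L^{q-1})
\simeq H^{q-1}(X,\Lambda^{p+q-1}M\otimes L).
\]
Hence $k_{p,q}=0$ for $q\geqslant n+2$.

\emph{The rows other than the middle one.} Let $1\leqslant q\leqslant n+1$ with
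$q\neq(n+1)/2$. Fix $D$, and apply Theorem \ref{t1.3} to the system of
Corollary \ref{t2.4}. As $u$ is fixed and $p/r\to1/2$, each of the binomial
coefficients in \eqref{1.2} is asymptotic to $2^{1-u}\binom rp$. Thus
\eqref{1.2}, \eqref{1.5} and \eqref{2.9} give
\[
\limsup_{d\to\infty}\frac{k_{p,q}}{r\binom rp}\leqslant2CD^{-1/4}.
\]
Since $D$ is arbitrary, the limit is zero. This proves the second case of
\eqref{0.3}.

\emph{The middle row.} Let $n$ be odd and $q_0=(n+1)/2$. By \eqref{1.3},
$\dim H^0(X,L^j)$ is a polynomial in $j$ of degree $n$ for $j\geqslant1$. Hence
\[
h(x)=(1-x)^{n+1}\sum_{j\geqslant0}\dim H^0(X,L^j)\,x^j=\sum_ih_ix^i
\]
is a polynomial of degree at most $n+1$. By \eqref{1.4}, the coefficients of
$h/r$ converge to those of the Eulerian polynomial
$(1-x)^{n+1}\sum_{j\geqslant1}j^nx^j$. By Euler's classical formula, the value
of this polynomial at $x=-1$ is $(-1)^{q_0}T_n$.

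Put $w=p+q_0$. The Euler characteristic of the Koszul complex of total degree
$w$ is the coefficient of $x^w$ in $(1+x)^{r-n}h(-x)$. Therefore
\[
\sum_q(-1)^qk_{w-q,q}=\sum_i(-1)^ih_i\binom{r-n}{w-i}
=\big((-1)^{q_0}T_n+o(1)\big)\,2^{-n}\,r\binom rp .
\]
We have just shown that the terms with $q\neq q_0$ are $o(r\binom rp)$. This
proves the first case of \eqref{0.3}. \qed

\subsection{The last row of a product}\label{s3.2}
Let $X=\bP^2\times\bP^m$ with $m=n-2\geqslant2$, and let $L=\cO(d,d)$. Put
$V=H^0(X,L)$ and $N=\dim V=r+1$, so that $N\asymp d^n$. The powers of $L$ have
no cohomology in degrees $0<i<n$. Green's duality theorem
\cite[Theorem 2.c.6]{G} therefore identifies the dual of $K_{p,n}(X;L)$ with
the Koszul cohomology at $\Lambda^{r-n-p}V\otimes H^0(X,K_X\otimes L)$. As
$H^0(X,K_X)=0$, this reads
\begin{equation}\label{3.1}
k_{p,n}(X;L)=\dim Z_{r-n-p},
\end{equation}
where $Z_s$ is the kernel of $\psi$ on
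$\Lambda^sV\otimes H^0(X,K_X\otimes L)$. Put $Z=\bigoplus_sZ_s$. We first show
that $Z$ is very small.

\begin{prop}\label{t3.1}
There is $c_0>0$ such that $\dim Z\leqslant2^N\exp(-c_0d^m)$ for large $d$.
\end{prop}

\begin{proof}
Let $x_0,x_1,x_2$ be the homogeneous coordinates of $\bP^2$. Let $W$ be the
space of polynomials on $\bC^m$ of degree at most $d$. Put
\[
U=\bigoplus_{i=0}^2x_i^d\otimes W\subset V,\qquad u=\dim U,\qquad b=d-m-1 .
\]
By the first page of the spectral sequence of Section \ref{s1.1},
$\dim Z\leqslant2^{N-u}\dim Z(U)$, where $Z(U)$ is the corresponding kernel
with $U$ in place of $V$.

We have $K_X\otimes L=\cO(d-3,b)$. The three subspaces
$x_i^d\,H^0(\bP^2,\cO(d-3))$ of $H^0(\bP^2,\cO(2d-3))$ are independent, so the
equation $\psi z=0$ splits into three equations. More precisely,
$Z(U)=H^0(\bP^2,\cO(d-3))\otimes Z'$, where $Z'$ is the space of polynomial
maps $z:\bC^m\to\Lambda U$ of degree at most $b$ such that
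\begin{equation}\label{3.2}
\psi_i(y)z(y)=0\qquad\text{for all }y\in\bC^m\text{ and }i=0,1,2.
\end{equation}
Here $\psi_i(y)$ is the contraction with the functional
$(f_0,f_1,f_2)\mapsto f_i(y)$ on $U$.

By translation invariance, the spaces $E_y=\{z(y):z\in Z'\}$ all have the same
dimension. An element of $Z'$ is determined by its values at $\binom{b+m}m$
suitable points. Hence
\begin{equation}\label{3.3}
\dim Z\leqslant Cd^n\,2^{N-u}\dim E_0 .
\end{equation}

Let $\xi\in\bC^m$, and let $t_0,\dots,t_b\in\bC$ be distinct. For $z\in Z'$ the
polynomial
\[
t\longmapsto\psi_{i_0}(t_0\xi)\cdots\psi_{i_b}(t_b\xi)\,z(t\xi)
\]
has degree at most $b$. By \eqref{3.2} it vanishes at $t_0,\dots,t_b$, so it is
zero. By continuity the same holds for arbitrary $t_0,\dots,t_b$. Now the
functionals $f\mapsto f_i(t\xi)$, $t\in\bC$, span the functionals
\[
\phi_{i,j,\xi}(f)=f_i^{(j)}(\xi),\qquad0\leqslant j\leqslant d,
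\]
where $f_i^{(j)}$ is the homogeneous part of degree $j$ of $f_i$. We conclude
that $E_0$ is annihilated by any product of $b+1$ contractions with functionals
$\phi_{i,j,\xi}$ having the same $\xi$.

Let $e=\lceil d/6\rceil$. Choose a set $\Xi$ of $\binom{e+m-1}{m-1}$ vectors,
with first coordinate $1$, on which the forms of degree $e$ take arbitrary
values. Multiplying by powers of the first coordinate, we see that the same is
true in every degree $j\geqslant e$. Hence the $\phi_{i,j,\xi}$ with
$\xi\in\Xi$ and $e\leqslant j\leqslant d$ are linearly independent. We complete
them to a basis of $U^*$. The dual basis of $U$ then contains $\#\Xi$ disjoint
groups of $g=3(d-e+1)\geqslant5d/2$ vectors, one group for each $\xi$.

The space $E_0$ lies in the span of the exterior monomials which contain at
most $b$ vectors from each group. Since $b\leqslant2g/5$, Hoeffding's
inequality bounds the proportion of such monomials by
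$\exp(-\#\Xi\,g/50)$. As $\#\Xi\,g\asymp d^m$, the proposition follows from
\eqref{3.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t0.4}]
We pass to initial monomials, as in \cite{AHH}. Choose bases
$e_1,\dots,e_N$ of $V$ and $(f_\beta)$ of $H^0(X,K_X\otimes L)$. Order the
monomials $e_I\otimes f_\beta$ first by $\sum_{i\in I}2^i$ and then by $\beta$.
Let $\cF_\beta$ be the family of sets $I$ such that $e_I\otimes f_\beta$ is the
leading monomial of an element of $Z$. The space $Z$ is stable under
contractions. If $z$ has leading monomial $e_I\otimes f_\beta$ and $i\in I$,
then $\iota_iz$ has leading monomial $e_{I\setminus\{i\}}\otimes f_\beta$. So
$\cF_\beta$ is closed under taking subsets.

Let $\rho_{\beta,s}$ be the proportion of the $s$-element subsets of
$\{1,\dots,N\}$ which belong to $\cF_\beta$. Then
\begin{equation}\label{3.4}
\dim Z_s=\binom Ns\sum_\beta\rho_{\beta,s}.
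\end{equation}
The inequality of Bollob\'as and Thomason \cite{BT} states that for every
family closed under subsets,
\begin{equation}\label{3.5}
\rho_{s'}\leqslant\rho_s^{\,s'/s}\qquad\text{for }1\leqslant s\leqslant s'
\leqslant N .
\end{equation}

Take $s=r-n-p_d$ and $s'=r-n-p'_d$. Then $s=N/2+O(1)$ and
$s'-s=a\sqrt r/2+O(1)$. Since $\binom Ns\asymp2^N/\sqrt N$, Proposition
\ref{t3.1} and \eqref{3.4} give $\rho_{\beta,s}\leqslant\exp(-c_0d^m/2)$ for all
$\beta$ when $d$ is large. Moreover $(s'-s)/s\sim a/\sqrt r\asymp a\,d^{-n/2}$.
By \eqref{3.5} there is $c>0$, independent of $a$, such that for large $d$
\[
\rho_{\beta,s'}\leqslant\rho_{\beta,s}\cdot\rho_{\beta,s}^{\,(s'-s)/s}
\leqslant\rho_{\beta,s}\exp\big(-2c\,a\,d^{(n-4)/2}\big).
\]
Finally $\binom N{s'}/\binom Ns\to e^{-a^2/2}$. We sum over $\beta$ and use
\eqref{3.1} and \eqref{3.4}. Since $d^{(n-4)/2}\geqslant1$, we obtain
\eqref{0.5}.

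If \eqref{0.1} held for $q=n$, the ratio $k_{p'_d,n}/k_{p_d,n}$ would tend to
$e^{-a^2/2}$. By \eqref{0.5} its upper limit is at most $e^{-a^2/2-ca}$. The
proof of Theorem \ref{t0.4} is complete.
\end{proof}

\end{document}
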